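\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}

\numberwithin{equation}{section}

\begin{document}

\title[Gaussian statistics for a soliton condensate]{Gaussian statistics for a soliton condensate\\ of focusing NLS}
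\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bound states of $N$ solitons of the focusing cubic nonlinear Schr\"odinger equation, with eigenvalues drawn from a Laguerre ensemble and independent random norming constants. As $N\to\infty$, they converge in law to a random solution that is stationary in space and time, has the same mean conserved densities as the unit plane wave, and is a standard complex Gaussian at every point. This proves, for an explicit soliton condensate, the Rayleigh law observed in the long-time statistics of modulational instability.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns random solutions $u:\R_t\times\R_x\to\C$ of the focusing cubic nonlinear Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
i\partial_t u=-\partial_x^2u-2|u|^2u .
\end{equation}

The plane wave $e^{2it}$ is an unstable solution of \eqref{NLS}. Agafontsev and Zakharov \cite{AZ} found numerically that when it is seeded with noise, it approaches a statistically stationary state; see \cite{KARS} for experiments. This state is the basic example of integrable turbulence \cite{Zakharov}. It is strongly nonlinear, and yet its amplitude appears to obey Rayleigh's law $\PP(|u|>r)=e^{-r^2}$, just as for a linear superposition of random waves. Gelash et al.\ \cite{Gelash} proposed that this state is the large-$N$ limit of a bound state of $N$ solitons with random phases, now called a soliton condensate, and they supported this with simulations. To our knowledge, it has remained open whether any such limit exists and obeys Rayleigh's law. We will prove both statements for an explicit ensemble.

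Bound states are given by a closed formula. For $0<\eta_1<\dots<\eta_N$ and $a_1,\dots,a_N\in\C$, let
\begin{equation}\label{M}
e_j=1,\qquad \gamma_j(t,x)=a_je^{-\eta_jx+i\eta_j^2t},\qquad M_{jk}=\frac{1+\gamma_j\overline\gamma_k}{\eta_j+\eta_k}.
\end{equation}
By \cite[Proposition~2.1 and Corollary~2.3]{HKVZ}, the matrix $M$ is positive definite and
\begin{equation}\label{soliton}
u(t,x)=e^\dagger M^{-1}\gamma
\end{equation}
solves \eqref{NLS}. One calls $i\eta_j$ the eigenvalues and $a_j$ the norming constants.

We write $u_N$ for the random solution obtained as follows. The vector $\eta$ has density proportional to
\begin{equation}\label{eta law}
\prod_{j<k}(\eta_j^2-\eta_k^2)^2\prod_{j}\eta_j^2e^{-N\eta_j^2},
\end{equation}
so that the $\eta_j^2$ form a Laguerre unitary ensemble and the $\eta_j$ fill out $[0,2]$ as $N\to\infty$. The $a_j$ are independent of $\eta$ and of each other, and each has density
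\begin{equation}\label{a law}
\pi^{-1}(1+|a|^2)^{-2},\qquad a\in\C .
\end{equation}
In particular, their phases are uniform. We call a complex random variable \emph{standard Gaussian} if it has density $\pi^{-1}e^{-|z|^2}$.

\begin{theorem}\label{T:main}
For every $N\geq1$ and $t\in\R$, the value $u_N(t,0)$ is standard Gaussian. As $N\to\infty$, the solutions $u_N$ converge in law in $C^\infty(\R^2)$ to a random global solution $u$ of \eqref{NLS}. The law of $u$ is invariant under translations in $t$ and $x$, and $u(t,x)$ is standard Gaussian at every point. Consequently,
\[
\lim_{N\to\infty}\PP\bigl(|u_N(t,x)|>r\bigr)=e^{-r^2}\qtq{for all} t,x\in\R \text{ and } r\geq0 .
\]
\end{theorem}

A state produced by the instability of the plane wave should inherit its conserved quantities. Recall that the polynomial conserved densities of \eqref{NLS} are $\rho_n[u]=u\Gamma_n$, where
\begin{equation}\label{Gamma}
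\Gamma_1=\overline u\qtq{and}\Gamma_{n+1}=i\Gamma_n'-u\sum_{k=1}^{n-1}\Gamma_k\Gamma_{n-k},
\end{equation}
and primes denote $x$-derivatives. For example, $\rho_1=|u|^2$ and $\rho_3=-u\overline u''-|u|^4$.

\begin{theorem}\label{T:densities}
The limit $u$ in Theorem~\ref{T:main} satisfies
\begin{equation}\label{E:densities}
\sup_{L>0}\ \E\,\Bigl|\int_0^L\bigl(\rho_n[u](t,x)-\rho_n[1]\bigr)\,dx\Bigr|^2<\infty
\end{equation}
for all $n\geq1$ and $t\in\R$. The spatial average of $\rho_n[u]$ is almost surely $\rho_n[1]$. Moreover, $\E|u'|^2=1$ and $\E|u|^4=2$.
\end{theorem}

Thus the potential energy of $u$ is $-2$ times its kinetic energy, which is the ratio measured in \cite{AZ}.

The phases need not be random initially, because the flow randomizes them. The method also applies to norming constants of unit modulus, at the center of the bound state.

\begin{theorem}\label{T:phases}
Let $v$ be a random solution of the form \eqref{soliton}.

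\textup{(i)} Suppose that $\eta$ and the moduli $|a_j|$ have the same joint law as for $u_N$, while the phases of the $a_j$ are arbitrary. Then $v(\tau+\cdot,\cdot)$ converges in law to $u_N$ as $\tau\to\infty$.

\textup{(ii)} Suppose instead that $|a_j|=1$ and that $\eta$ has density proportional to
\begin{equation}\label{eta law 2}
\prod_{j<k}|\eta_j^2-\eta_k^2|\prod_j\eta_je^{-N\eta_j^2/2}.
\end{equation}
If the phases are uniform and independent of $\eta$ and of each other, then $v(t,0)/\sqrt2$ is standard Gaussian for every $t$. For arbitrary phases, this holds in the limit $t\to\infty$.
\end{theorem}

Most of what is known about soliton condensates comes from the kinetic theory of soliton gases; see \cite{ET} and the survey \cite{Survey}. Within that theory, Congy et al.\ \cite{Congy} derived the value $\E|u|^4=2$. Their argument presupposes the limiting gas and does not determine the distribution of $u$.

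Rigorous large-$N$ limits of multisolitons were obtained in \cite{BGO,GGJM,GGMN,GMM}. There the norming constants are values of a regular function, so sums over solitons become integrals and the limit is deterministic. Gaussian variables do appear in \cite{GGMN}, where the eigenvalues are random, but as vanishing fluctuations around that limit. Independent phases destroy this mechanism, and the limit in Theorem~\ref{T:main} is itself random.

Let us be clear about what is not proved. We do not show that a noisy plane wave converges to $u$, nor that $u$ is ergodic. We also do not treat the deterministic eigenvalues used in the simulations of \cite{Gelash}. Some hypothesis on the local spacing of the eigenvalues cannot be avoided. We will see in Section~\ref{S:2} that if they come in sufficiently close pairs, then $u(0,0)$ is close to zero, whatever their limiting density.

Our starting point is the work of Haque, Killip, Vi\c{s}an, and Zhang \cite{HKVZ} on norm inflation for mKdV. They analyze \eqref{soliton} for large $N$ with the Satsuma--Yajima \cite{SY} parameters $\eta_j=2j-1$ and $a_j=(-1)^j$. Their idea is to regard a broad bump as a large collection of solitons and to average in time, so that the phases of these solitons decouple. Under mKdV the solitons separate, and the quantity to be averaged becomes a sum of $N$ wave packets. Under \eqref{NLS} they stay together forever, so we must average the nonlinear expression \eqref{soliton} itself.

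We do this by finding a different sum. In Section~\ref{S:2}, we show that \eqref{soliton} is one entry of the second coefficient of a polynomial with quaternion coefficients. This is a form of the Darboux matrix of Neugebauer and Meinel \cite{NM}. As in \cite{BM,SW}, the equation then acts on matrix functions defined outside a large circle.

In Section~\ref{S:3}, we realize this polynomial as the annihilator of a random vector under a Gaussian quaternionic matrix. The tridiagonal reduction of Trotter \cite{Trotter} and Dumitriu--Edelman \cite{DE} then exhibits $u_N(0,0)$ as a sum of $N$ independent Gaussians. It also shows that the normalized polynomial converges to the solution of a linear stochastic differential equation. Characteristic polynomials of the Gaussian $\beta$-ensembles were studied through their recurrences in \cite{LP}, and a stochastic equation of the same shape as ours appears in \cite{BGLW}.

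Translation invariance does not hold for finite $N$. In Section~\ref{S:4}, we recover it in the limit from a measure-preserving flow on the matrix model, and then prove the three theorems.

\section{Multisolitons and quaternionic polynomials}\label{S:2}

This section is deterministic. Its purpose is to encode \eqref{soliton} in a way that survives the limit $N\to\infty$.

We identify the quaternions $\HH$ with the complex matrices
\[
q=\begin{pmatrix}\alpha&\beta\\-\overline\beta&\overline\alpha\end{pmatrix},
\]
and write $|q|^2=\det q$, $\Re q=\frac12\tr q$, and $\ii=\diag(i,-i)$. The traceless quaternions form the space $\HH_0$; they are anti-Hermitian. A quaternion that annihilates a nonzero vector of $\C^2$ is zero.

A \emph{quaternionic polynomial} is a matrix function $Q(\lambda)=\sum c_k\lambda^k$ of $\lambda\in\C$ with $c_k\in\HH$. Setting $\nu^\perp=(-\overline\nu_2,\overline\nu_1)^T$ for $\nu\in\C^2$, we have
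\begin{equation}\label{perp}
(Q(\lambda)\nu)^\perp=Q(\overline\lambda)\nu^\perp .
\end{equation}

\begin{proposition}\label{P:poly}
With the notation \eqref{M}, let $\nu_j=(\gamma_j,i)^T$ and consider the conditions
\begin{equation}\label{interp}
Q(i\eta_j)\nu_j=0\qtq{for}1\leq j\leq N.
\end{equation}
No nonzero quaternionic polynomial of degree less than $N$ satisfies \eqref{interp}. Exactly one of the form $P(\lambda)=\lambda^N-S\lambda^{N-1}+\cdots$ does. Moreover,
\begin{equation}\label{E:poly}
\det P=\prod_j(\lambda^2+\eta_j^2),\qquad S\in\HH_0,\qtq{and}S_{12}=e^\dagger M^{-1}\gamma .
\end{equation}
\end{proposition}

\begin{proof}
Suppose $Q=c\lambda^N+\cdots$ satisfies \eqref{interp}, with $c\in\{0,1\}$. By \eqref{perp}, we also have $Q(-i\eta_k)\nu_k^\perp=0$. Partial fractions therefore give
\begin{equation}\label{pf}
\frac{Q(\lambda)}{\prod_k(\lambda+i\eta_k)}=c+\sum_k\frac{\xi_k\nu_k^\dagger}{\lambda+i\eta_k}
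\end{equation}
for some $\xi_k\in\C^2$. As $\nu_k^\dagger\nu_j=1+\gamma_j\overline\gamma_k$, the conditions \eqref{interp} become
\begin{equation}\label{xi}
c\,\nu_j=i\sum_kM_{jk}\,\xi_k .
\end{equation}

If $c=0$, then $Q=0$, because $M$ is invertible. Thus $Q\mapsto(Q(i\eta_j)\nu_j)_j$ is an injective real-linear map from the polynomials of degree less than $N$ to $(\C^2)^N$. Both spaces have real dimension $4N$, so this map is bijective. The existence and uniqueness of $P$ follow.

If $c=1$, then \eqref{xi} shows that the first components of the $\xi_k$ form the vector $-iM^{-1}\gamma$. Comparing the $(1,2)$ entries of \eqref{pf} at order $\lambda^{-1}$ gives
\[
-S_{12}=(-i)\,e^\dagger(-iM^{-1}\gamma)=-e^\dagger M^{-1}\gamma .
\]
Lastly, $\det P$ is monic of degree $2N$ and vanishes at every $\pm i\eta_j$. This identifies $\det P$, and its coefficient of $\lambda^{2N-1}$ shows that $\tr S=0$.
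\end{proof}

We can now justify the remark about pairs. Let $N$ be even, suppose $\gamma_{2k-1}\neq\gamma_{2k}$, and let $\eta_{2k-1}\to\eta_{2k}$ for each $k$. In the limit, \eqref{interp} says that $Q(\pm i\eta_{2k})=0$ for each $k$. This linear system is still nondegenerate, so $P\to\prod_k(\lambda^2+\eta_{2k}^2)$ and $S\to0$.

We next describe the dependence of $P$ on $t$ and $x$. Let $\cE$ be the space of $2\times2$ matrix functions that are continuous on $\{|\lambda|\geq4\}\cup\{\infty\}$, are holomorphic in its interior, and have Laurent coefficients in $\HH$. We use the Hilbert--Schmidt norm on matrices and the supremum norm on $\cE$. This makes $\cE$ a separable real Banach space. Let
\[
\cG=\{\Psi\in\cE:\ \Psi(\infty)=I\text{ and }\det\Psi\equiv1\}.
\]

For $\Psi\in\cE$ with $\Psi(\infty)=I$, we define $S$, $U$, $W$ by the expansions
\[
\Psi=I-S\lambda^{-1}+\cdots\qtq{and}\Psi\ii\Psi^{-1}=\ii+2U\lambda^{-1}+2W\lambda^{-2}+\cdots,
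\]
and we set $u[\Psi]=S_{12}$. Both $U$ and $W$ lie in $\HH_0$ and are polynomials in the first two Laurent coefficients of $\Psi$. In particular,
\begin{equation}\label{U}
U=\tfrac12[\ii,S]=\begin{pmatrix}0&iu\\ i\overline u&0\end{pmatrix}\qtq{with}u=u[\Psi].
\end{equation}
Consider the vector fields
\begin{align*}
X(\Psi)&=\bigl(\tfrac\lambda2\ii+U\bigr)\Psi-\tfrac\lambda2\Psi\ii,\\
Y(\Psi)&=-\bigl(\tfrac{\lambda^2}2\ii+\lambda U+W\bigr)\Psi+\tfrac{\lambda^2}2\Psi\ii .
\end{align*}
By the definition of $U$ and $W$, both are $O(\lambda^{-1})$ at infinity. They are thus polynomial vector fields on the affine space $\{\Psi(\infty)=I\}$, and are Lipschitz on bounded sets. The same formulas define $X(P)$ and $Y(P)$ for a monic $P$ of degree $N$, using the expansion of $P\ii P^{-1}$. These are polynomials of degree less than $N$.

\begin{lemma}\label{L:flows}
The flows $\phi^X_x$ and $\phi^Y_t$ of these vector fields preserve $\cG$ and have the following properties.

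\textup{(i)} The first flow is global, with $\|\phi^X_x\Psi\|\leq e^{4|x|}\|\Psi\|$. As long as the second exists,
\begin{equation}\label{t bound}
\|\phi^Y_t\Psi\|\leq\|\Psi\|\exp\Bigl(16|t|+4\Bigl|\int_0^t\bigl|u[\phi^Y_\tau\Psi]\bigr|\,d\tau\Bigr|\Bigr).
\end{equation}

\textup{(ii)} Right multiplication by a diagonal element of $\cG$ commutes with both flows and does not change $u[\Psi]$.

\textup{(iii)} Suppose $\eta_N<4$, and let $P(t,x)$ be the polynomial of Proposition~\ref{P:poly}. Then $\Psi=P/\sqrt{\det P}$ lies in $\cG$ and solves $\partial_x\Psi=X(\Psi)$ and $\partial_t\Psi=Y(\Psi)$. The function $u[\Psi(t,x)]$ is the solution \eqref{soliton}.
\end{lemma}

Here and below, the square root is the branch asymptotic to $\lambda^N$.

\begin{proof}
The flows preserve $\det\Psi$ because $\ii$, $U$, and $W$ are traceless. When we differentiate $\|\Psi(\lambda)\|^2$, the anti-Hermitian terms $U\Psi$ in $X$ and $W\Psi$ in $Y$ make no contribution. Estimating the other terms on $|\lambda|=4$ and using the maximum principle gives (i).

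Right multiplication by a diagonal matrix leaves $\Psi\ii\Psi^{-1}$ unchanged. This gives (ii), in view of \eqref{U}.

For (iii), let $D=\exp(\frac12(\lambda x-\lambda^2t)\ii)$. At $\lambda=i\eta_j$, the vector $D\nu_j(0,0)$ is a nonzero multiple of $\nu_j(t,x)$. Hence $PD\nu_j(0,0)=0$ at this point for all $(t,x)$. Differentiating, we find that $\partial_xP+\frac\lambda2P\ii$ and $\partial_tP-\frac{\lambda^2}2P\ii$ satisfy \eqref{interp}. So does any left multiple of $P$. Therefore $\partial_xP-X(P)$ and $\partial_tP-Y(P)$ satisfy \eqref{interp}. They have degree less than $N$, so they vanish. By \eqref{E:poly}, $\sqrt{\det P}=\lambda^N(1+O(\lambda^{-2}))$ does not depend on $(t,x)$, and the claims follow.
\end{proof}

\section{Asymptotics of the random $N$-soliton}\label{S:3}

Let $P$ be the polynomial associated to $u_N$ at $t=x=0$. We set $\Psi_N=P/\sqrt{\det P}$ if $\eta_N<4$, and $\Psi_N=I$ otherwise. Our goal in this section is to find the limit of $\Psi_N$.

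Let $B_s$ be a Brownian motion in $\HH_0\cong\R^3$ whose three coordinates each have variance $s/2$. For $|\lambda|\geq3$, let $\Phi(\lambda)$ be the value at $s=1$ of the solution of the It\^o equation
\begin{equation}\label{SDE}
d\Phi_s=-g(s)\,dB_s\,\Phi_s,\qquad\Phi_0=I,\qquad g(s)=\bigl(\lambda^2+4(1-s)\bigr)^{-1/2},
\end{equation}
where $g(s)\sim\lambda^{-1}$ at infinity.

\begin{theorem}\label{T:limit}
The function $\Psi_\infty=(1+4\lambda^{-2})^{-3/16}\Phi$ has a version that lies in $\cG$. Its Laurent coefficients have finite moments of all orders, and $\Psi_N\to\Psi_\infty$ in law in $\cE$.
\end{theorem}

The proof uses a random matrix model for $P$. Let $A$ be an $N\times N$ matrix with entries in $\HH$ and $A^\dagger=-A$, and let $w\in\HH^N$ be a row vector. We give the pair $(A,w)$ the Gaussian density proportional to
\begin{equation}\label{Gauss}
\exp\bigl(-N|A|^2-N|w|^2\bigr),\qtq{where}|A|^2=\sum|A_{jk}|^2 .
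\end{equation}
Almost surely, $A=O\diag(\eta_j\ii)O^\dagger$ with $0<\eta_1<\dots<\eta_N$ and $O$ in the quaternionic unitary group $Sp(N)$. By Weyl's integration formula, $\eta$ has the density \eqref{eta law}. This is the ensemble of class C in \cite{AlZ}.

For a quaternionic polynomial $Q=\sum c_k\lambda^k$, we define the row vector
\[
Q\bullet w=\sum_kc_k\,wA^k .
\]
We call $(A,w)$ \emph{cyclic} if $Q\bullet w\neq0$ for every nonzero $Q$ of degree less than $N$. In this case, there is a unique monic $P$ of degree $N$ with $P\bullet w=0$, and it depends smoothly on $(A,w)$.

\begin{lemma}\label{L:model}
Almost surely, $(A,w)$ is cyclic. Its polynomial $P$ has the same law as the polynomial associated to $u_N$ at $t=x=0$. For every cyclic pair, $\det P=\det(\lambda-A)$, where $A$ is regarded as a complex $2N\times2N$ matrix.
\end{lemma}

\begin{proof}
Choose $O$ as a measurable function of $A$. Then $wO$ is independent of $A$ and has the same law as $w$. Let $\omega_j\in\C^2$ be the first column of its $j$-th entry. The $\omega_j$ are independent isotropic Gaussian vectors. Hence $\omega_j$ is a multiple of $(a_j,i)^T$, where the $a_j$ are independent with density \eqref{a law}.

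The $j$-th entry of $(Q\bullet w)O$ is $\sum c_k(wO)_j(\eta_j\ii)^k$, and its first column is $Q(i\eta_j)\omega_j$. Thus $Q\bullet w=0$ if and only if \eqref{interp} holds with $\gamma_j=a_j$. Proposition~\ref{P:poly} now gives all three claims almost surely. The formula for $\det P$ extends to every cyclic pair by continuity.
\end{proof}

\begin{lemma}\label{L:tri}
There is an orthonormal basis of rows $q_1=w/|w|,q_2,\dots,q_N$ with
\begin{equation}\label{tri}
q_kA=-r_{k-1}q_{k-1}+b_kq_k+r_kq_{k+1},\qquad r_0=r_N=0,
\end{equation}
where $b_1,\dots,b_N\in\HH_0$ and $r_1,\dots,r_{N-1}>0$ are all independent. Each $b_k$ has the law of $B_{1/N}$, and $4Nr_k^2$ is $\chi^2$-distributed with $4(N-k)$ degrees of freedom. Moreover, $P=P_N$, where $P_{-1}=0$, $P_0=I$, and
\begin{equation}\label{rec}
P_k=(\lambda-b_k)P_{k-1}+r_{k-1}^2P_{k-2}.
\end{equation}
In particular,
\begin{equation}\label{S sum}
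S=b_1+\dots+b_N .
\end{equation}
\end{lemma}

\begin{proof}
Condition on $w$. The law of $A$ is invariant under conjugation by $Sp(N)$, so we may assume that $q_1=(1,0,\dots,0)$. Write
\[
A=\begin{pmatrix}b_1&v\\-v^\dagger&A'\end{pmatrix}.
\]
The density of $A$ factors as $e^{-N|b_1|^2}e^{-2N|v|^2}e^{-N|A'|^2}$. We set $r_1=|v|$ and $q_2=(0,v)/r_1$, and then repeat the argument with $(A',v)$ in place of $(A,w)$. This gives \eqref{tri} and the stated laws.

By \eqref{tri} and induction, $P_k\bullet q_1=r_1\cdots r_k\,q_{k+1}$ for $k<N$, and $P_N\bullet q_1=0$. Left multiplication by the real number $|w|$ shows that $P_N\bullet w=0$, so $P=P_N$. Comparing the second coefficients in \eqref{rec} gives \eqref{S sum}.
\end{proof}

Let $J$ be the real antisymmetric tridiagonal matrix with $J_{k,k+1}=r_k$. In the basis $q_k$, we have $A=J+\diag(b_k)$. The tail bounds for $\chi^2$ variables show that the event
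\[
\Omega_N=\bigl\{|r_k^2-(1-\tfrac kN)|\leq N^{-1/4}\text{ for all }1\leq k<N\bigr\}
\]
has probability tending to one. For large $N$, we have $\|J\|_\op\leq\frac52$ on $\Omega_N$. As $\max|b_k|\to0$ and $|w|^2\to2$ in probability, we obtain
\begin{equation}\label{norms}
\PP\bigl(\|A\|_\op\leq3\text{ and }|w|\leq2\bigr)\to1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:limit}]
We may take $b_k=B_{k/N}-B_{(k-1)/N}$, with the $r_k$ independent of $B$. Let
\[
d(\lambda)=\det(\lambda-J)\qtq{and}R=(\lambda-J)^{-1}.
\]

By \eqref{rec}, $P$ is a linear combination of the ordered products $b_{k_n}\cdots b_{k_1}$ with $k_1<\dots<k_n$. The coefficients are scalars, and they are the same as if the $b_k$ commuted. In that case, $P$ would be $\det(\lambda-J-\diag(b_k))$. So the coefficient of such a product is $(-1)^n$ times the principal minor of $\lambda-J$ that omits $K=\{k_1,\dots,k_n\}$. Jacobi's identity for complementary minors then gives
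\begin{equation}\label{chaos}
\frac Pd=\sum_{n\geq0}(-1)^n\sum_{k_1<\dots<k_n}\det(R_K)\,b_{k_n}\cdots b_{k_1},
\end{equation}
where $R_K=(R_{kl})_{k,l\in K}$. On the other hand, Picard iteration of \eqref{SDE} gives
\begin{equation}\label{chaos 2}
\Phi=\sum_{n\geq0}(-1)^n\int_{0<s_1<\dots<s_n<1}g(s_1)\cdots g(s_n)\,dB_{s_n}\cdots dB_{s_1}.
\end{equation}

Conditionally on $J$, the series \eqref{chaos} has the same form as \eqref{chaos 2}. Its $n$-th kernel is $\det(R_K)$ with $k_i=\lceil Ns_i\rceil$, or zero if two of the $k_i$ coincide. We compare the kernels on $\Omega_N$, for $|\lambda|\geq3$ and large $N$. The series $R=\sum\lambda^{-p-1}J^p$ gives
\[
\|R\|_\op\leq2,\qquad|\det(R_K)|\leq2^n,\qtq{and}|R_{kl}|\leq2\bigl(\tfrac56\bigr)^{|k-l|}.
\]
If $k/N\to s\in(0,1)$, then counting closed walks shows that
\[
R_{kk}\to\sum_{p\geq0}\binom{2p}{p}(s-1)^p\lambda^{-2p-1}=g(s).
\]
For fixed $0<s_1<\dots<s_n<1$, it follows that $\det(R_K)\to g(s_1)\cdots g(s_n)$. The convergence is uniform over $|\lambda|\geq3$ and over $\Omega_N$.

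Iterated integrals of different orders are orthogonal. By the It\^o isometry, the one of order $n$ with scalar kernel $\kappa$ has mean square $2(\frac32)^n\int|\kappa|^2$. The domain of integration has volume $1/n!$, so dominated convergence yields
\begin{equation}\label{L2 conv}
\sup_{|\lambda|\geq3}\E\Bigl[1_{\Omega_N}\bigl\|\tfrac{P(\lambda)}{d(\lambda)}-\Phi(\lambda)\bigr\|^2\Bigr]\to0 .
\end{equation}

On $\Omega_N$, the function $P/d$ is holomorphic for $|\lambda|\geq3$, has quaternion coefficients, and equals $I$ at infinity. Integrating \eqref{L2 conv} over $|\lambda|=3$ shows that $P/d$ converges in probability in the Hardy space of $\{|\lambda|>3\}$, and so also in $\cE$. Its limit is a version of $\Phi$.

Since $\tr dB=0$ and $\det(dB)=\frac32\,ds$, It\^o's formula gives $d\det\Phi_s=\frac32g(s)^2\det\Phi_s\,ds$. Hence $\det\Phi=(1+4\lambda^{-2})^{3/8}$ and $\Psi_\infty=\Phi/\sqrt{\det\Phi}\in\cG$. By \eqref{norms}, $\Psi_N=(P/d)/\sqrt{\det(P/d)}$ with probability tending to one, where this root equals $1$ at infinity. Thus $\Psi_N\to\Psi_\infty$ in probability.

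Finally, the $n$-th term of \eqref{chaos 2} is $O(\lambda^{-n})$. Each Laurent coefficient of $\Psi_\infty$ is therefore a finite sum of iterated It\^o integrals with bounded kernels, and so it has moments of all orders.
\end{proof}

We will need one more consequence of Lemma~\ref{L:tri}. Let
\begin{equation}\label{m}
m_N(\lambda)=\tfrac12\,w(\lambda-A)^{-1}w^\dagger\qtq{and}m(\lambda)=\tfrac12\bigl(\sqrt{\lambda^2+4}-\lambda\bigr).
\end{equation}
The function $m$ is the solution of $\lambda m=1-m^2$ that vanishes at infinity.

\begin{lemma}\label{L:m}
We have $m_N\to mI$ in probability in $\cE$.
\end{lemma}

\begin{proof}
The coefficient of $\lambda^{-p-1}$ in $m_N$ is $\frac12|w|^2q_1A^pq_1^\dagger$. For each fixed $k$, we have $b_k\to0$ and $r_k\to1$ in probability. By \eqref{tri}, this coefficient therefore tends to zero if $p$ is odd. If $p=2l$, it tends to $(-1)^l$ times the $l$-th Catalan number. These limits are the Laurent coefficients of $m$. The tail of the series is controlled by \eqref{norms}.
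\end{proof}

\section{Gaussian statistics of the condensate}\label{S:4}

In this section we prove the theorems stated in the introduction. The main step is the following invariance property, from which we will deduce that the limit is stationary in $x$. Let
\[
\widetilde\phi_x\Psi=(\phi^X_x\Psi)\,e^{-xm\ii}.
\]
The last factor is a diagonal element of $\cG$. By Lemma~\ref{L:flows}, $\widetilde\phi_x$ is the flow of the vector field $\widetilde X(\Psi)=X(\Psi)-m\Psi\ii$.

\begin{proposition}\label{P:invariance}
For every $x\in\R$, the law of $\widetilde\phi_x\Psi_\infty$ is that of $\Psi_\infty$.
\end{proposition}

In the matrix model, spatial translation corresponds to the flow $\dot w=\frac12\ii wA$, which does not preserve the measure \eqref{Gauss}. We repair this by a rank-one perturbation of $A$:
\begin{equation}\label{flow}
\dot w=\tfrac12\,\ii\,wA,\qquad\dot A=\tfrac12\,w^\dagger\ii\,w .
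\end{equation}

\begin{lemma}\label{L:exact}
The flow \eqref{flow} is global and preserves both the measure \eqref{Gauss} and the set of cyclic pairs. On this set,
\begin{equation}\label{P dot}
\dot P=X(P)-P\,m_N\,\ii .
\end{equation}
\end{lemma}

\begin{proof}
Using $A^\dagger=-A$ and $\Re(qq')=\Re(q'q)$, we compute that the derivatives of $|w|^2$ and $|A|^2$ are $\Re(\ii wAw^\dagger)$ and $-\Re(\ii wAw^\dagger)$, respectively. So $|A|^2+|w|^2$ is conserved and the flow is global.

The flow is also divergence free. Indeed, $\dot A$ does not depend on $A$, and the real-linear map $q\mapsto\ii qA_{jj}$ on $\HH$ has trace $4\Re(\ii)\Re(A_{jj})=0$. Thus \eqref{Gauss} is preserved.

A pair fails to be cyclic exactly when there is a proper left $\HH$-subspace $V$ of row vectors with $w\in V$ and $VA\subseteq V$. For fixed $V$, these conditions define a linear space of pairs, and the vector field \eqref{flow} is tangent to it. So the non-cyclic pairs form an invariant set, and hence so do the cyclic ones.

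Now write $P=\sum c_k\lambda^k$ and differentiate the identity $P\bullet w=0$. This gives
\[
\dot P\bullet w+\tfrac12(\lambda P\ii)\bullet w+\tfrac12\sum_k\sum_{l<k}c_k(wA^lw^\dagger)\,\ii\,wA^{k-1-l}=0 .
\]
For $n\geq0$, the coefficient of $\lambda^{-n-1}$ in $Pm_N$ is $\frac12(P\bullet w)A^nw^\dagger=0$. Hence $Pm_N$ is a polynomial of degree less than $N$, and the last term above equals $(Pm_N\ii)\bullet w$. We also have $((\frac\lambda2\ii+U)P)\bullet w=0$. Subtracting, we obtain
\[
\bigl(\dot P-X(P)+Pm_N\ii\bigr)\bullet w=0 .
\]
The polynomial in parentheses has degree less than $N$, so it vanishes by cyclicity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:invariance}]
By the group property, it suffices to treat $x=L>0$. Let $(A_x,w_x)$ solve \eqref{flow} with initial data distributed according to \eqref{Gauss}. Let $\Psi_N(x)$ and $m_N(x)$ be the associated functions. By Lemma~\ref{L:exact}, their laws do not depend on $x$.

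There is an absolute constant $\delta>0$ with the following property: if $\|A\|_\op\leq3$ and $|w|\leq2$ at some point, then $\|A\|_\op\leq\frac72$ and $|w|\leq3$ for the next $\delta$ units of the flow. We apply \eqref{norms} at the points $0,\delta,2\delta,\dots$ of $[0,L]$. This produces an event $F_N$, with $\PP(F_N)\to1$, on which the weaker bounds hold throughout $[0,L]$.

By \eqref{P dot}, the logarithmic derivative of $\det P$ along the flow is $-\tr(m_N\ii)$. On $F_N$, we therefore have
\begin{equation}\label{perturbed}
\partial_x\Psi_N=\widetilde X(\Psi_N)-\Psi_N\varepsilon_N,\qtq{where}\varepsilon_N=m_N\ii-\tfrac12\tr(m_N\ii)I-m\ii .
\end{equation}
On this event, $\|\varepsilon_N(x)\|$ is bounded by an absolute constant. For each $x$, it tends to zero in probability by Lemma~\ref{L:m}. By Fubini and dominated convergence,
\[
\E\Bigl[1_{F_N}\int_0^L\|\varepsilon_N(x)\|\,dx\Bigr]\to0 .
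\]

As in Lemma~\ref{L:flows}(i), both $\Psi_N(x)$ and $\widetilde\phi_x\Psi_N(0)$ have norm at most $e^{CL}\|\Psi_N(0)\|$ for $0\leq x\leq L$, on $F_N$. The variables $\|\Psi_N(0)\|$ are tight by Theorem~\ref{T:limit}, and $\widetilde X$ is Lipschitz on bounded sets. Gronwall's inequality applied to \eqref{perturbed} now gives
\[
\Psi_N(L)-\widetilde\phi_L\Psi_N(0)\to0\quad\text{in probability.}
\]
The first term converges in law to $\Psi_\infty$, and the second to $\widetilde\phi_L\Psi_\infty$. So these have the same law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By \eqref{E:poly} and \eqref{S sum}, $u_N(0,0)$ has the law of the $(1,2)$ entry of $B_1$, which is standard Gaussian. Translation in time multiplies $a_j$ by $e^{i\eta_j^2t}$, and this does not change the joint law of $\eta$ and $a$. So the law of $u_N$ is invariant under time translation. The first assertion follows.

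By Theorem~\ref{T:limit} and Skorokhod's theorem, we may assume that $\Psi_N\to\Psi_\infty$ almost surely. Let
\[
\Psi_N(t,x)=\phi^X_x\phi^Y_t\Psi_N .
\]
By Lemma~\ref{L:flows}(iii), this solves both $\partial_x\Psi=X(\Psi)$ and $\partial_t\Psi=Y(\Psi)$. The function $u[\Psi_N(t,x)]$ is $u_N$ when $\eta_N<4$ and is zero otherwise. By \eqref{norms}, the second case has probability tending to zero.

We first show that $\phi^Y_t\Psi_\infty$ exists for all time, by using stationarity as in \cite{Bourgain}. For each $T>0$, we have
\[
\E\int_{-T}^T\bigl|u[\Psi_N(t,0)]\bigr|\,dt\leq2T .
\]
By Fatou's lemma and \eqref{t bound}, the random variable
\[
K=\liminf_{N\to\infty}\,\sup_{|t|\leq T}\|\phi^Y_t\Psi_N\|
\]
is almost surely finite. Continuous dependence on the initial data shows that $\|\phi^Y_t\Psi_\infty\|\leq K$ for every $|t|\leq T$ in the maximal interval of existence. That interval must therefore contain $[-T,T]$.

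Continuous dependence now shows that $\Psi_N(t,x)$ converges to
\[
\Psi(t,x)=\phi^X_x\phi^Y_t\Psi_\infty
\]
locally uniformly in $(t,x)$. The limit again solves both differential equations. By these equations, every derivative of $u[\Psi_N(t,x)]$ is a fixed polynomial in finitely many Laurent coefficients of $\Psi_N(t,x)$ and their conjugates. Hence $u_N$ converges in law in $C^\infty(\R^2)$ to $u(t,x)=u[\Psi(t,x)]$. It follows that $u$ solves \eqref{NLS}, that its law is invariant under time translation, and that $u(0,0)$ is standard Gaussian.

It remains to treat translations in space. Fix $x_0\in\R$. By Lemma~\ref{L:flows}(ii), the function $\Psi(t,x_0+x)e^{-x_0m\ii}$ solves both differential equations, and it produces the solution $u(t,x_0+x)$. Its value at the origin is $\widetilde\phi_{x_0}\Psi_\infty$. By uniqueness, it equals $\phi^X_x\phi^Y_t\widetilde\phi_{x_0}\Psi_\infty$. Proposition~\ref{P:invariance} then shows that $u(\cdot,x_0+\cdot)$ has the same law as $u$. In particular, $u(t,x)$ is standard Gaussian for all $t$ and $x$.
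\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:densities}]
We may take $t=0$. Let $(p,r)^T$ be the first column of $\widetilde\phi_x\Psi_\infty$. By \eqref{U} and the definition of $\widetilde X$,
\[
p'=iur-imp\qtq{and}r'=-i\lambda r+i\overline up-imr .
\]
Near $\lambda=\infty$, the quotient $\Gamma=r/p$ therefore satisfies
\[
\lambda\Gamma=\overline u+i\Gamma'-u\Gamma^2\qtq{and}(\log p)'=i(u\Gamma-m).
\]
The first identity shows that $\Gamma=\sum_{n\geq1}\Gamma_n\lambda^{-n}$ with $\Gamma_n$ as in \eqref{Gamma}. Since $\lambda m=1-m^2$, the same recursion gives $m=\sum\rho_n[1]\lambda^{-n}$. Writing $\log p=\sum Z_n(x)\lambda^{-n}$ and integrating the second identity, we obtain
\[
i\int_0^L\bigl(\rho_n[u]-\rho_n[1]\bigr)\,dx=Z_n(L)-Z_n(0).
\]

By Proposition~\ref{P:invariance}, $Z_n(L)$ has the same law as $Z_n(0)$. The latter is a polynomial in the Laurent coefficients of $\Psi_\infty$, so it is square integrable. This proves \eqref{E:densities}.

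For the same reason, every polynomial in $u$, $\overline u$, and their derivatives is integrable. By Birkhoff's theorem, the spatial average of $\rho_n[u]$ exists almost surely, and by \eqref{E:densities} it equals $\rho_n[1]$. In particular, $\E\rho_3[u]=-1$. Stationarity gives $\E[u\overline u'']=-\E|u'|^2$, while Theorem~\ref{T:main} gives $\E|u|^4=2$. Hence $\E|u'|^2=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:phases}]
Let $\theta_j$ be the phase of $a_j$. Translating time by $\tau$ replaces it by $\theta_j+\eta_j^2\tau$. Let $f$ be bounded and continuous and let $k\in\Z^N\setminus\{0\}$. Conditioning on $\eta$, we find that
\[
\E\Bigl[f(\eta,|a_1|,\dots,|a_N|)\,e^{i\sum k_j(\theta_j+\eta_j^2\tau)}\Bigr]=\E\Bigl[h(\eta)\,e^{i\tau\sum k_j\eta_j^2}\Bigr]
\]
for a bounded function $h$ that does not depend on $\tau$. As $(\eta_j^2)$ has a density, this tends to zero by the Riemann--Lebesgue lemma. In the limit $\tau\to\infty$, the phases are thus uniform and independent of each other, of $\eta$, and of the moduli. The solution \eqref{soliton} depends continuously on its parameters. This proves (i), and it reduces (ii) to the case of uniform phases and $t=0$.

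For that case we adapt Lemmas~\ref{L:model} and~\ref{L:tri}. We identify $z\in\C$ with the quaternion $\diag(z,\overline z)$ and set $\jj=\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$, so that $\jj z=\overline z\jj$. Let $Z$ be a complex symmetric $N\times N$ matrix with density proportional to $e^{-N|Z|^2/2}$. Let $w\in\C^N$ be an independent row of independent standard Gaussians. The matrix $A=Z\jj$ is anti-Hermitian, and its law is invariant under conjugation by $U(N)$.

Takagi's factorization $Z=O\diag(\eta_k)O^T$, with $O\in U(N)$, gives $A=O\diag(\eta_k\jj)O^\dagger$. Here $\eta$ has the density \eqref{eta law 2}; this is class CI in \cite{AlZ}. The entries $z_k$ of $wO$ are independent standard Gaussians, independent of $\eta$. Since $\jj(1,i)^T=i(1,i)^T$, the $k$-th entry of $(Q\bullet w)O$ maps $(1,i)^T$ to $Q(i\eta_k)(z_k,i\overline z_k)^T$. So $Q\bullet w=0$ is equivalent to \eqref{interp} with $\gamma_k=z_k/\overline z_k$, and these numbers are independent and uniform on the unit circle. Thus $v(0,0)$ has the law of $S_{12}$ for this pair $(A,w)$.

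We now run the proof of Lemma~\ref{L:tri}, using $U(N)$ in place of $Sp(N)$. The first step gives $b_1=Z_{11}\jj$, and the next starting vector is $\jj$ times a complex row. Multiplying a starting vector on the left by $\jj$ replaces every subsequent $b_k$ by $\jj b_k\jj^{-1}$. This maps $z\jj$ to $\overline z\jj$, so it preserves the law of $Z_{11}\jj$. By induction, the $b_k$ are independent and each has this law. As $\E|Z_{11}|^2=2/N$, it follows from \eqref{S sum} that $S_{12}/\sqrt2$ is standard Gaussian.
\end{proof}

\end{document}
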